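\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newcommand{\pr}[1]{\mathbb{P}\left[#1\right]}
\newcommand{\E}[1]{\mathbb{E}\left[#1\right]}
\newcommand{\R}{\mathbb{R}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\dd}{\,\mathrm{d}}

\begin{document}
\title{{\sc Exact persistence asymptotics and an integral test for fractional Brownian motion with moving boundaries}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We study the probability that a fractional Brownian motion (FBM) with arbitrary Hurst index $H\in(0,1)$ stays below a function $f$ up to time $T$.\\
For monotone $f$, we show that it is asymptotic to a positive multiple of $T^{-(1-H)}$ if and only if $\int_1^\infty |f(t)|t^{-1-H}\dd t<\infty$, and we find the leading correction when the integral diverges and $f(t)=o(t^H)$. If $f(t)=O(t^\gamma)$ with $\gamma<H$, the relative error is polynomially small, in continuous and in discrete time. For $H>1/2$, the exact order is new even for a constant boundary. As applications, we obtain exact asymptotics for the moments of the steady-state current and for the law of the last zero.
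\end{abstract}

\section{Introduction}
Let $(X_t)_{t\ge0}$ be a FBM with Hurst index $H\in(0,1)$, that is, the continuous centered Gaussian process with $\E{X_sX_t}=\frac12(s^{2H}+t^{2H}-|t-s|^{2H})$. By a \emph{boundary} we mean a function $f\colon(0,\infty)\to(-\infty,\infty]$ that is bounded below on bounded sets and satisfies $\liminf_{t\downarrow0}f(t)>0$. The associated persistence probability is
\[
 p_f(T):=\pr{X_t\le f(t),\ 0<t\le T},\qquad T>0 .
\]
Discrete time corresponds to taking $f=\infty$ off the integers.

Most earlier work concerns $f\equiv1$. Molchan (\cite{molchan}) proved that
\begin{equation}\label{eq:molchan}
 p_1(T)=T^{-(1-H)+o(1)},\qquad T\to\infty .
\end{equation}
The error was reduced to powers of $\log T$ in \cite{aurzada}, and the powers were improved in \cite{agp} and \cite{pengrao}. For $H<1/2$, M\"onch (\cite{moench}) has recently shown that $p_1(T)\sim CT^{-(1-H)}$, with a representation of $C$. His proof uses the fact that the inverse covariance matrices of FBM have nonpositive off-diagonal entries in that range. For $H>1/2$, the best bounds known to us are those of \cite[Theorem~12]{agp}:
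\[
 c\,T^{-(1-H)}(\log T)^{-1/(2H)}\le p_1(T)\le C\,T^{-(1-H)} .
\]

Moving boundaries arise in the model of Oshanin, Rosso and Schehr (\cite{ors}) for a current through a disordered chain. With this motivation, Aurzada and Baumgarten (\cite[Proposition~1]{ab}) treated $f(t)=Y_0\pm Y_1(\log(1+t))^\beta$. They showed that $T^{1-H}p_f(T)$ lies between two powers of $\log T$, and that it is bounded above for the decreasing boundary if $\beta\ge1$. They also asked which boundaries leave the decay unchanged. For Brownian motion, the classical answer is an integral test due to Uchiyama (\cite{uchiyama}) and Novikov (\cite{novikov}). In this article, we prove such a test for every $H$. The results are as follows.

\begin{itemize}
\item We determine the exact asymptotics under an integral condition, with no regularity assumption on $f$. For integers $n\ge1$, put $f_*(n):=\inf_{n\le t<n+1}f(t)$.

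\begin{thm}\label{thm:main}
Let $H\in(0,1)$ and let $f$ be a boundary.
\begin{enumerate}
\item If $f_*(n)=O(n^\gamma)$ for some $\gamma\in[0,H)$, there are $C(f)\in(0,\infty)$ and $\kappa=\kappa(H,\gamma)>0$ such that
\[
 p_f(T)=C(f)\,T^{-(1-H)}\left(1+O(T^{-\kappa})\right),\qquad T\to\infty .
\]
\item If $|f_*(n)|\le F(n)$ for all large $n$, where $F\ge 0$ is nondecreasing and $\int_1^\infty F(t)t^{-1-H}\dd t<\infty$, then $p_f(T)\sim C(f)\,T^{-(1-H)}$ for some $C(f)\in(0,\infty)$.
\end{enumerate}
\end{thm}
Part 1 covers the constant boundary and the logarithmic boundaries of \cite{ab}.

\item We show that the integral condition is optimal and describe what happens beyond it. Write $\Lambda_f(T):=\int_1^Tf(t)t^{-1-H}\dd t$.

\begin{thm}\label{thm:test}
For each $H\in(0,1)$, there is $\lambda=\lambda(H)\in(0,\infty)$ such that the following holds for every real-valued boundary $f$.
\begin{enumerate}
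\item If $f$ is monotone, $\lim_{T\to\infty}T^{1-H}p_f(T)$ exists in $[0,\infty]$. It is zero if $\Lambda_f(\infty)=-\infty$, infinite if $\Lambda_f(\infty)=\infty$, and positive and finite otherwise.
\item If $f$ is monotone, $f(t)=o(t^H)$ and $|\Lambda_f(\infty)|=\infty$, then
\[
 p_f(T)=T^{-(1-H)}\exp\left((\lambda+o(1))\Lambda_f(T)\right).
\]
\item Let $f$ be $C^2$ on $[1,\infty)$ with $|f(t)|+t|f'(t)|+t^2|f''(t)|\le F(t)$ there, where $F$ is nondecreasing and $\int_1^\infty F(t)^2t^{-1-2H}\dd t<\infty$. Then, for some $C'(f)\in(0,\infty)$,
\[
 p_f(T)\sim C'(f)\,T^{-(1-H)}\exp\left(\lambda\Lambda_f(T)\right).
\]
\end{enumerate}
\end{thm}
For example, $f(t)=1+at^H/\log(e+t)$ with $a\in\R$ gives $p_f(T)\sim C\,T^{-(1-H)}(\log T)^{a\lambda}$.

\item In Proposition~\ref{prop:related}, we deduce exact asymptotics for all positive moments of the steady-state current and for the last zero of $X$ in $(0,1)$.
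\end{itemize}

The proofs rest on the observation that, after conditioning on persistence, constraints on distant time scales are almost independent. This follows from convexity (Lemma~\ref{lem:four}) and needs no sign condition on the inverse covariance. It yields a pure power law, whose exponent is then read off from \eqref{eq:molchan}. Apart from standard Gaussian tools, \eqref{eq:molchan} is the only earlier persistence result that we use. The three items occupy Sections~\ref{sec:main}, \ref{sec:test} and \ref{sec:related}, in this order.

\section{Survival probability under the integral condition}\label{sec:main}
This section contains the proof of Theorem~\ref{thm:main}. We work with the Lamperti transform $Z_u:=e^{-Hu}X_{e^u}$, $u\in\R$. It is stationary with covariance function
\[
 r(u)=\tfrac12\left(e^{-H|u|}+e^{H|u|}-e^{H|u|}(1-e^{-|u|})^{2H}\right)>0 .
\]
Let $\|\cdot\|$ be the norm of its Cameron--Martin space. For $h$ in this space, let $W(h)$ be the element of the Gaussian space of $Z$ with $\E{W(h)Z_u}=h(u)$ for all $u$; its variance is $\|h\|^2$.

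For $g\colon\R\to(-\infty,\infty]$, set
\[
 \Omega(g):=\{Z_u\le g(u)\ \text{for all }u\in\R\},\qquad \Phi(g):=\log\pr{\Omega(g)} .
\]
The event $\Omega(g)$ corresponds to a closed convex subset of $C(\R)$. By the Lindel\"of property, it is determined by countably many of its constraints. For an interval $I$, let $g_I$ equal $g$ on $I$ and $\infty$ elsewhere, and put $\Phi_I(g):=\Phi(g_I)$. For $M\ge0$, let $\G_M$ be the set of all $g\ge-M$ with $\Phi(g)>-\infty$. Unless stated otherwise, constants $c>0$ depend only on $H$, and constants $C$ only on $H$ and $M$.

We will use the following standard facts (see \cite{bogachev,lifshits}).
\begin{enumerate}
\item[(a)] $\Phi$ is nondecreasing, invariant under time shifts and continuous along decreasing sequences. It is concave, because Gaussian measures are log-concave.
\item[(b)] $\omega(x):=\pr{\max_{[0,1]}Z>x}\le Ce^{-cx^2}$ for $x\ge0$.
\item[(c)] By the Cameron--Martin formula, $\pr{\Omega(g+h)}=e^{-\|h\|^2/2}\,\E{e^{-W(h)};\Omega(g)}$.
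\item[(d)] Since $r\ge0$, Slepian's lemma gives $\Phi_{[0,n]}(y)\ge n\,\Phi_{[0,1]}(y)$ for constants $y\in\R$ and integers $n\ge1$.
\end{enumerate}

We start with the properties of $r$ that we need. The spectral density of $Z$ is known; we derive it because its continuation to a strip matters here.

\begin{lem}\label{lem:spectral}
There is $\delta=\delta(H)>0$ such that $u\mapsto r(u)(\cosh(\delta u)-\frac12)$ is a positive definite function. Moreover, the covariance matrices of $Z$ at distinct times are invertible, and $\|h\|^2\le C\int(h^2+(h'')^2)$ for all $h\in C_c^2(\R)$.
\end{lem}

\begin{proof}
Let $H_0:=\min\{H,1-H\}$. As $r(u)=O(e^{-H_0|u|})$, the function $\rho(z):=\int_\R e^{-zu}r(u)\dd u$ is analytic for $|\Re z|<H_0$. The beta integral gives
\[
 2\int_0^\infty e^{-zu}r(u)\dd u=\frac1{z+H}+\frac1{z-H}-\frac{\Gamma(2H+1)\Gamma(z-H)}{\Gamma(z+H+1)}
\]
for $\Re z>H$, and hence for $\Re z>-H_0$ by continuation. Adding the same identity for $-z$ and using the reflection formula, we obtain
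\[
 \rho(z)=\pi^{-1}\Gamma(2H+1)\sin(\pi H)\cos(\pi z)\,\Gamma(z-H)\Gamma(-z-H).
\]
Thus $\rho(iy)>0$ for real $y$. By Stirling's formula,
\[
 \rho(x+iy)\sim\Gamma(2H+1)\sin(\pi H)\,|y|^{-1-2H},\qquad |y|\to\infty,
\]
uniformly in $|x|\le H_0/2$. Consequently $\rho(x+iy)/\rho(iy)\to1$ as $x\to0$, uniformly in $y\in\R$. The Fourier transform of $r(u)(\cosh(\delta u)-\frac12)$ is $\Re\rho(\delta+iy)-\frac12\rho(iy)$, which is therefore positive for small $\delta$. The other two claims follow from $\rho(iy)\ge c/(1+y^4)$ and $\|h\|^2=\frac1{2\pi}\int|\hat h(y)|^2/\rho(iy)\dd y$.
\end{proof}

In particular, by (c), adding a function in $C_c^2(\R)$ to $g$ preserves the finiteness of $\Phi(g)$. So $\Phi_{[0,1]}(-M)>-\infty$, and (d) gives
\begin{equation}\label{eq:crude}
 \Phi_I(g)\ge-C(1+|I|)\qquad\text{for all }g\ge-M\text{ and all bounded intervals }I.
\end{equation}

The next lemma is the key step. It bounds the interaction between two perturbations of a boundary, uniformly in the boundary. The proof adapts two ideas from statistical mechanics. One is conjugation by exponential weights, as in Combes and Thomas (\cite{ct}) and Helffer and Sj\"ostrand (\cite{hs}); see also \cite{menz}. The other is an energy estimate for coupled Langevin dynamics, as in Funaki and Spohn (\cite{fs}).

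\begin{lem}\label{lem:four}
If $\Phi(g)>-\infty$ and $a,b\in C_c^2(\R)$, then
\[
 |\Phi(g+a+b)-\Phi(g+a)-\Phi(g+b)+\Phi(g)|\le2\,\|e^{\delta\cdot}a\|\,\|e^{-\delta\cdot}b\| .
\]
\end{lem}

\begin{proof}
Fix distinct points $u_1,\dots,u_n$ at which $g$ is finite, and identify functions with their vectors of values at these points. For $N>0$, let $V(x):=N\max\{x,0\}^2$ and
\[
 \Phi^N(g):=\log\E{\exp\Big(-\sum_iV(Z_{u_i}-g_i)\Big)},\qquad g\in\R^n .
\]
It suffices to prove the inequality for $\Phi^N$. Indeed, we may then let $N\to\infty$, and afterwards let the points exhaust a countable set that determines all four events.

Let $R:=(r(u_i-u_j))_{i,j}$ and $U_g(z):=\frac12\langle z,R^{-1}z\rangle+\sum_iV(z_i-g_i)$. Let $\mu(g)$ be the mean of the probability measure proportional to $e^{-U_g(z)}\dd z$. Substituting $z\mapsto z+g$ in the Gaussian integral and differentiating, we get
\begin{equation}\label{eq:grad}
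 \nabla\Phi^N(g)=-R^{-1}\mu(g).
\end{equation}
With a single $n$-dimensional Brownian motion $B$, consider
\begin{align*}
 \mathrm dY_t&=-\nabla U_g(Y_t)\dd t+\sqrt2\dd B_t, & Y_0&=0,\\
 \mathrm dY'_t&=-\nabla U_{g+b}(Y'_t)\dd t+\sqrt2\dd B_t, & Y'_0&=b.
\end{align*}
Both potentials are strongly convex with Lipschitz gradient. Hence each solution approaches, at an exponential rate, the stationary solution of its equation driven by $B$. For $y_t:=Y_t'-Y_t$, this shows that
\begin{equation}\label{eq:means}
 \E{y_t}\to\mu(g+b)-\mu(g),\qquad t\to\infty .
\end{equation}
The path $w_t:=y_t-b$ is continuously differentiable, with $w_0=0$ and
\[
 \dot w=-R^{-1}y-v,\qquad v_i:=V'(Y_i-g_i+w_i)-V'(Y_i-g_i).
\]
Since $V$ is convex, $w_iv_i\ge0$ for each $i$.

Put $D:=\mathrm{diag}(e^{-\delta u_i})$, $q:=DR^{-1}y$ and $\sigma:=\langle q,Rq\rangle^{1/2}$. By symmetrization and Lemma~\ref{lem:spectral},
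\[
 \langle Dy,q\rangle=\langle DRD^{-1}q,q\rangle=\sum_{i,j}q_iq_j\,r(u_i-u_j)\cosh(\delta(u_i-u_j))\ge\tfrac12\sigma^2 .
\]
Also, $|\langle h,x\rangle|=|\E{W(h)\sum_ix_iZ_{u_i}}|\le\|h\|\langle x,Rx\rangle^{1/2}$ for all $x\in\R^n$ and $h\in C_c^2(\R)$. Let $\beta:=\|e^{-\delta\cdot}b\|$. Because $D$ is diagonal, $\langle D^2w,v\rangle\ge0$, and therefore
\[
 \frac12\frac{\mathrm d}{\mathrm dt}|Dw|^2\le-\langle D^2(y-b),R^{-1}y\rangle=-\langle Dy,q\rangle+\langle Db,q\rangle\le-\tfrac12\sigma^2+\beta\sigma .
\]
As $w_0=0$, integration gives $\int_0^t\sigma_s^2\dd s\le2\beta\int_0^t\sigma_s\dd s$. By the Cauchy--Schwarz inequality, $t^{-1}\int_0^t\sigma_s\dd s\le2\beta$. Moreover,
\[
 |\langle a,R^{-1}y\rangle|=|\langle D^{-1}a,q\rangle|\le\|e^{\delta\cdot}a\|\,\sigma .
\]
Average this over $[0,t]$, take expectations and let $t\to\infty$. By \eqref{eq:grad} and \eqref{eq:means},
\[
 |\langle a,\nabla\Phi^N(g+b)-\nabla\Phi^N(g)\rangle|\le2\beta\,\|e^{\delta\cdot}a\| .
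\]
Finally, replace $g$ by $g+sa$ and integrate over $s\in[0,1]$.
\end{proof}

A first consequence is that $\Phi$ is Lipschitz continuous for the norm $|h|_*:=\sum_{k\in\mathbb Z}\sup_{[k,k+1]}|h|$. This is the origin of the integral condition.

\begin{lem}\label{lem:lip}
If $g\in\G_M$, $|h|_*<\infty$ and $g+h\ge-M$, then $|\Phi(g+h)-\Phi(g)|\le C|h|_*$.
\end{lem}

\begin{proof}
Fix a smooth $\chi$ with $1_{[0,1]}\le\chi\le1_{[-1,2]}$, and let $\chi_k:=\chi(\cdot-k)$. We first show that
\begin{equation}\label{eq:bump}
 \Phi(g)-\Phi(g-\chi_k)\le C,\qquad g\in\G_M,\ k\in\mathbb Z .
\end{equation}
By (a), we may assume that $k=0$ and that $g=\infty$ outside some interval $[-n,n]$. Write $S(g):=\Phi(g)-\Phi(g-\chi_0)$. By Lemma~\ref{lem:four}, adding $t\chi_j$ to a boundary changes $S$ by at most $C|t|e^{-\delta|j|}$. Here $t\chi_j$ plays the role of $b$ if $j\ge0$, and of $a$ if $j<0$.

By (b), there is $K=K(H)>0$ with $\sum_{j\in\mathbb Z}\omega(K+|j|)\le1/2$. Set $b:=\sum_{|j|\le n}(M+K+1+|j|)\chi_j$. Then $g+b-\chi_0\ge K+|j|$ on $[j,j+1]$ for $|j|\le n$. Hence $\pr{\Omega(g+b-\chi_0)}\ge1/2$ and $S(g+b)\le\log2$. Removing the terms of $b$ one at a time yields
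\[
 S(g)\le\log2+C\sum_{j\in\mathbb Z}(M+K+1+|j|)e^{-\delta|j|},
\]
which proves \eqref{eq:bump}.

Now let $\alpha_k:=\sup_{[k,k+1]}|h|$, and suppose that $\sum_k\alpha_k\le1$. The function $g-\sum_{|k|\le n}\alpha_k\chi_k$ is a convex combination of $g$ and the functions $g-\chi_k$. By (a) and \eqref{eq:bump},
\[
 \Phi(g+h)\ge\Phi\Big(g-\sum_k\alpha_k\chi_k\Big)\ge\Phi(g)-C|h|_* .
\]
In particular $g+h\in\G_M$, so we may exchange $g$ and $g+h$ to get the reverse bound. For general $h$, divide the segment from $g$ to $g+h$ into pieces of norm at most one.
\end{proof}

Changing the time horizon is not a smooth perturbation of the boundary. The next lemma allows us to replace it by one.

\begin{lem}\label{lem:approx}
Let $\alpha>0$, $L\ge1$ and $\eta:=e^{-\alpha L}$, and let $I$ be a compact interval with $|I|\le10L$. If $g,\tilde g\ge-M$ and
\[
 \tilde g(u)\ge\min\Big\{L,\ \inf_{v\in I,\,|v-u|\le2\eta}g(v)\Big\}-\eta,\qquad u\in I,
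\]
then $\Phi_I(\tilde g)\ge\Phi_I(g)-Ce^{-\alpha HL/4}$, where $C=C(H,M,\alpha)$.
\end{lem}

\begin{proof}
By \eqref{eq:crude}, we may assume that $L$ is large. Let $\epsilon:=\eta^{H/2}\ge\eta$. Let $\mathcal B$ be the event that $\max_IZ>L-1$, or that $|Z_u-Z_v|>\epsilon$ for some $u,v\in I$ with $|u-v|\le2\eta$.

We have $\E{(Z_u-Z_v)^2}\le C|u-v|^{2H}$. By Dudley's bound and Gaussian concentration, the oscillation of $Z$ on an interval of length $4\eta$ exceeds $\epsilon$ with probability at most $C\exp(-c\eta^{-H})$. A union bound over $O(L/\eta)$ such intervals, together with (b), gives $\pr{\mathcal B}\le Ce^{-cL^2}$.

Outside $\mathcal B$, the inequality $Z\le g-2\epsilon$ on $I$ implies $Z\le\tilde g$ on $I$. Hence, by Lemma~\ref{lem:lip} (with $M+2$ in place of $M$),
\[
 e^{\Phi_I(\tilde g)}\ge e^{\Phi_I(g-2\epsilon)}-\pr{\mathcal B}\ge e^{\Phi_I(g)-CL\epsilon}-Ce^{-cL^2}.
\]
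Since $\Phi_I(g)\ge-CL$ by \eqref{eq:crude}, the claim follows.
\end{proof}

We can now show that arbitrary changes of the boundary in two distant regions act almost independently.

\begin{lem}\label{lem:decouple}
Let $L\ge1$ and $x\in\R$, and let $I$ be a compact interval with $|I|\le10L$. Let $g_{ij}\ge-M$, $i,j\in\{0,1\}$, satisfy $g_{0j}=g_{1j}$ on $(x,\infty)$ and $g_{i0}=g_{i1}$ on $(-\infty,x+L)$. Then
\[
 |\Phi_I(g_{11})-\Phi_I(g_{10})-\Phi_I(g_{01})+\Phi_I(g_{00})|\le Ce^{-cL}.
\]
\end{lem}

\begin{proof}
We may assume that $x=0$, that all $g_{ij}$ are infinite outside $I$ and, by \eqref{eq:crude}, that $L\ge4$. Let $\eta:=e^{-\delta L/5}$, and fix a smooth probability density $\phi$ supported in $(-1,1)$. Put
\[
 G_{ij}(u):=\min\Big\{L,\inf_{|v-u|<\eta}g_{ij}(v)\Big\},\qquad \tilde g_{ij}(u):=\int G_{ij}(u+\eta v)\phi(v)\dd v .
\]
The integral exists because $G_{ij}$ is bounded and upper semicontinuous. We have $\min\{L,\inf_{|v-u|\le2\eta}g_{ij}(v)\}\le\tilde g_{ij}(u)\le g_{ij}(u)$. Hence Lemma~\ref{lem:approx} gives $|\Phi_I(\tilde g_{ij})-\Phi_I(g_{ij})|\le Ce^{-cL}$.

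Let $a:=\tilde g_{10}-\tilde g_{00}$ and $b:=\tilde g_{01}-\tilde g_{00}$. By assumption, $\tilde g_{0j}=\tilde g_{1j}$ on $[2,\infty)$ and $\tilde g_{i0}=\tilde g_{i1}$ on $(-\infty,L-2]$. Thus $a=0$ on the first half-line, $b=0$ on the second, and $\tilde g_{11}=\tilde g_{00}+a+b$ everywhere. The functions $a$ and $b$ are smooth. They have compact support, since all $\tilde g_{ij}$ equal $L$ far from $I$. Together with their first two derivatives, they are bounded by $CL\eta^{-2}$. So Lemma~\ref{lem:spectral} yields
\[
 \|e^{\delta\cdot}a\|\,\|e^{-\delta\cdot}b\|\le CL^2\eta^{-4}e^{-\delta L}=CL^2e^{-\delta L/5}.
\]
It remains to apply Lemma~\ref{lem:four} to $(\tilde g_{00})_I$.
\end{proof}

From now on, given a boundary $f$, we write
\[
 g(u):=e^{-Hu}f(e^u),\qquad \Psi(L):=\log p_f(e^L)=\Phi_{(-\infty,L]}(g),\qquad \psi(L):=\Phi_{[0,L]}(0).
\]

\begin{proof}[Proof of part 1 of Theorem~\ref{thm:main}]
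Here $c$ may also depend on $\gamma$, and the other constants on $f$. All estimates hold for large $L$, uniformly in $s,t\in[0,1]$. Note that $g\ge-M$ for some $M$. Let $I:=[-L,L+t]$.

\textit{Step 1: Small times.} There is $\epsilon>0$ such that $g(u)\ge\epsilon e^{-Hu}$ near $-\infty$. By (b),
\[
 0\le e^{\Phi_I(g)}-e^{\Psi(L+t)}\le\sum_{j\ge0}\omega(\epsilon e^{H(L+j)})\le Ce^{-L^2}.
\]
By \eqref{eq:crude}, it follows that $\Psi(L+t)=\Phi_I(g)+O(e^{-L})$. In particular, $\Psi$ is finite.

\textit{Step 2: Large times.} Let $g^L$ equal $g$ on $(-\infty,L/2]$ and $0$ on $(L/2,\infty)$. Put $\eta:=e^{-(H-\gamma)L/3}$. The assumption on $f_*$ gives $g\ge-\eta$ on $(L/2,\infty)$. It also shows that every subinterval of $(L/2,\infty)$ of length $\eta$ contains a point $v$ with $g(v)\le\eta$. Indeed, the image of such an interval under $\exp$ has length at least $e^{L/2}\eta\ge3$, so it contains an interval $[n,n+1)$. Therefore Lemma~\ref{lem:approx} applies to the pair $g,g^L$ in both orders, and
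\[
 \Psi(L+t)=\Phi_{[-L,L+t]}(g^L)+O(e^{-cL}).
\]

\textit{Step 3: Decoupling.} Apply Lemma~\ref{lem:decouple} on the interval $[-L,L+1]$, with $x=L/2$ and with $L/2$ in place of $L$, to
\[
 g_{0j}:=(g^L)_{[-L,L+jt]},\qquad g_{1j}:=0_{[-s,L+jt]} .
\]
By Step 2 and stationarity,
\begin{equation}\label{eq:increment}
 \Psi(L+t)-\Psi(L)=\psi(L+s+t)-\psi(L+s)+O(e^{-cL}).
\end{equation}

\textit{Step 4: Conclusion.} Let $d_t(L):=\psi(L+t)-\psi(L)$. The left side of \eqref{eq:increment} does not depend on $s$, so $d_t(L+s)-d_t(L)=O(e^{-cL})$. Summing, we find a function $d$ with $d_t(L)=d(t)+O(e^{-cL})$. This function is nonincreasing, and it is additive on $[0,1]$ because $d_{t+t'}(L)=d_t(L)+d_{t'}(L+t)$. Hence $d(t)=-\theta t$ for some $\theta$, which does not depend on $f$.

Now \eqref{eq:increment} reads
\begin{equation}\label{eq:increment2}
 \Psi(L+t)-\Psi(L)=-\theta t+O(e^{-cL}).
\end{equation}
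Summing again, we see that $\Psi(L)+\theta L$ converges to a finite limit with error $O(e^{-cL})$. For $f\equiv1$, comparison with \eqref{eq:molchan} gives $\theta=1-H$. The claim follows with $L=\log T$.
\end{proof}

\begin{proof}[Proof of part 2 of Theorem~\ref{thm:main}]
Since $F$ is nondecreasing, the integral condition gives $\sum_{k\ge0}e^{-Hk}F(e^{k+1})<\infty$. In particular, $g\ge-M$ for some $M$. For large integers $m$, let $f_m(t):=f(t)$ for $t<m$ and $f_m(t):=f(t)-f_*(\lfloor t\rfloor)$ for $t\ge m$. Then $(f_m)_*(n)=0$ for $n\ge m$, so $\log(T^{1-H}p_{f_m}(T))$ has a finite limit by part 1. Moreover, $e^{-Hu}f_m(e^u)\ge-M$, so Lemma~\ref{lem:lip} gives
\[
 \sup_{T>0}|\log p_f(T)-\log p_{f_m}(T)|\le C\sum_{k\ge\log m-1}e^{-Hk}F(e^{k+1}).
\]
The right side tends to zero as $m\to\infty$. Thus $\log(T^{1-H}p_f(T))$ has a finite limit as well.
\end{proof}

\begin{remark}
For Section~\ref{sec:related}, we record a uniform bound. Let $\gamma\in[0,H)$ and $A\ge1$, and let $f$ be a boundary with $f_*(n)\le An^\gamma$ for all $n\ge1$. Then
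\begin{equation}\label{eq:uniform}
 p_f(T)\le C(H,\gamma)\,A^{(1-H)/(H-\gamma)}\,T^{-(1-H)},\qquad T>0 .
\end{equation}
Indeed, if $A=1$ and $f\ge1$, then Steps 1--4 work with $M=0$ and $\epsilon=1$. So \eqref{eq:increment2} holds for $L\ge L_0$, where $L_0$ and the implied constant depend only on $H$ and $\gamma$. Since $\Psi\le0$, this gives \eqref{eq:uniform}. In general, put $m:=\lceil A^{1/(H-\gamma)}\rceil$ and $\tilde f(t):=\max\{1,m^{-H}f(mt)\}$. Then $\tilde f_*(n)\le n^\gamma$, and $p_f(T)\le p_{\tilde f}(T/m)$ by self-similarity.
\end{remark}

\section{Proof of Theorem~\ref{thm:test}}\label{sec:test}
To go beyond the integral condition, we need the derivative of $\Phi$. For $g\in\G_M$ and $h\in C_c^2(\R)$, fact (c) gives
\[
 \ell_g(h):=\frac{\mathrm d}{\mathrm ds}\Phi(g+sh)\Big|_{s=0}=-\E{W(h)\mid\Omega(g)} .
\]
The functional $\ell_g$ is linear and positive, and $|\ell_g(h)|\le C|h|_*$ by Lemma~\ref{lem:lip}. Jensen's inequality in (c) and the concavity of $\Phi$ yield
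\begin{equation}\label{eq:taylor}
 \ell_g(h)-\tfrac12\|h\|^2\le\Phi(g+h)-\Phi(g)\le\ell_g(h).
\end{equation}
We first show that, deep inside an interval where $g$ vanishes, $\ell_g$ is close to a multiple of Lebesgue measure. Write $|h|_{C^2}:=\max_{0\le j\le2}\sup|h^{(j)}|$.

\begin{lem}\label{lem:local}
There is $\lambda=\lambda(H)\in[0,\infty)$ with the following property. If $d\ge0$, $g\in\G_M$ vanishes on $(-d,d)$, and $h\in C^2(\R)$ is supported in $[-1,1]$, then
\[
 \Big|\ell_g(h)-\lambda\int h\Big|\le Ce^{-cd}\,|h|_{C^2}.
\]
\end{lem}

\begin{proof}
Let $|h|_{C^2}\le1$. We allow $h$ to be supported in any interval $[-K,K]$, and let $C$ depend on $K$. Put $\Delta_x:=\Phi_{[-x,x]}(g+h)-\Phi_{[-x,x]}(g)$. For $2K+2\le x\le x'\le x+1$, we have
\[
 |\Delta_{x'}-\Delta_x|\le Ce^{-cx}.
\]
This follows from two applications of Lemma~\ref{lem:decouple} with $L=x/2$. In each of them, one index decides whether $h$ is added and the other moves one endpoint of the interval. Summing and using (a), we get $|\Phi(g+h)-\Phi(g)-\Delta_x|\le Ce^{-cx}$.

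Suppose that $g,g'\in\G_M$ both vanish on $(-d,d)$, where $d\ge2K+3$. They then have the same $\Delta_{d-1}$. Apply the last bound to $sh$ with $s:=e^{-cd/2}$, and use \eqref{eq:taylor}. This gives
\[
 |\ell_g(h)-\ell_{g'}(h)|\le Ce^{-cd}/s+Cs\le Ce^{-cd/2}.
\]
Hence $\ell(h):=\lim_n\ell_{0_{[-n,n]}}(h)$ exists for all $h\in C_c^2(\R)$, and $|\ell_g(h)-\ell(h)|\le Ce^{-cd/2}$ for $g$ and $h$ as above. This bound also holds for $d<2K+3$, because $|\ell_g(h)|\le C|h|_*$.

The same bound shows that the intervals $[-n+v,n+v]$ lead to the same limit for every $v\in\R$. So $\ell$ is a positive, translation invariant linear functional on $C_c^2(\R)$. It is therefore a nonnegative multiple of Lebesgue measure.
\end{proof}

\begin{lem}\label{lem:response}
Let $m\in\mathbb Z$ and $L\ge m$. Suppose that $g_{(-\infty,L]}\in\G_M$, that $g=0$ on $[m,L]$, and that $h\in C^2(\R)$ vanishes on $(-\infty,m-1]$. Put $\beta_k:=\max_{0\le j\le2}\sup_{[k-1,k+1]}|h^{(j)}|$. Then
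\[
 -C\sum_k\beta_k^2-C\max_k\beta_k\le\Phi_{(-\infty,L]}(g+h)-\Phi_{(-\infty,L]}(g)-\lambda\int_m^Lh\le C\max_k\beta_k,
\]
where $k$ ranges over the integers in $[m-1,L+1]$.
\end{lem}

\begin{proof}
We may assume that $g=\infty$ on $(L,\infty)$. Let $\varphi_k=\varphi(\cdot-k)$, $k\in\mathbb Z$, be a smooth partition of unity with $\varphi$ supported in $[-1,1]$. Put $\tilde h:=\sum_k\varphi_kh$, with $k$ in the stated range. Then $g+\tilde h=g+h$. Moreover, $\|\tilde h\|^2\le C\sum_k\beta_k^2$ by Lemma~\ref{lem:spectral}, and $|\int\tilde h-\int_m^Lh|\le C\max_k\beta_k$.

Let $d_k:=\max\{0,\min\{k-m,L-k\}\}$. By Lemma~\ref{lem:local} and stationarity,
\[
 \Big|\ell_g(\tilde h)-\lambda\int\tilde h\Big|\le C\sum_k\beta_ke^{-cd_k}\le C\max_k\beta_k .
\]
The claim now follows from \eqref{eq:taylor}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:test}]
Fix a smooth $\zeta\colon\R\to[0,1]$ with $\zeta=0$ on $(-\infty,-1]$ and $\zeta=1$ on $[0,\infty)$, and let $\zeta_m:=\zeta(\cdot-m)$.

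\textit{Positivity of $\lambda$:} For $K>0$, apply Lemma~\ref{lem:response} to the function $0_{[0,\infty)}$, with $m=0$ and $h=K\zeta$. Together with (d), this gives
\[
 n\log(1-\omega(K))\le\Phi_{[0,n]}(K)\le\psi(n)+\lambda Kn+CK .
\]
Since $\psi(n)/n\to-(1-H)$, we obtain $\lambda K\ge1-H+\log(1-\omega(K))$. The right side is positive for large $K$.

In parts 2 and 3, we have $f(t)=o(t^H)$. So $g\ge-M$ for some $M$, and $g(u)\to0$ as $u\to\infty$. Note that $\Lambda_f(e^L)=\int_0^Lg$. For integers $m\ge2$, the function $g_m:=(1-\zeta_m)g\ge-M$ corresponds to a boundary that vanishes on $[e^m,\infty)$. By Theorem~\ref{thm:main},
\begin{equation}\label{eq:base}
 \Phi_{(-\infty,L]}(g_m)+(1-H)L\quad\text{has a finite limit as }L\to\infty .
\end{equation}

\textit{Part 3:} Apply Lemma~\ref{lem:response} to $g_m$ and $h:=\zeta_mg$. Here $\beta_k\le Ce^{-Hk}F(e^{k+1})$, and this bound is square summable by assumption. Hence
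\[
 \sup_{L\ge m}\Big|\Psi(L)-\Phi_{(-\infty,L]}(g_m)-\lambda\int_m^Lg\Big|\to0,\qquad m\to\infty .
\]
By \eqref{eq:base}, $\Psi(L)+(1-H)L-\lambda\int_0^Lg$ satisfies the Cauchy criterion as $L\to\infty$. This proves part 3.

\textit{Part 2:} Here $g$ is eventually of one sign, so $|\int_0^Lg|\sim\int_0^L|g|\to\infty$. Fix $\epsilon\in(0,1)$. Let $\phi$ be a smooth probability density supported either in $(0,\epsilon)$ or in $(-\epsilon,0)$, and put
\[
 \bar g(u):=e^{-Hu}\int f(e^{u+v})\phi(v)\dd v=\int g(u+v)e^{Hv}\phi(v)\dd v,\qquad h:=\zeta_2\bar g .
\]
As $f$ is monotone, one choice of the support gives $g_2+h\ge g$ and the other gives $g_2+h\le g$.

In both cases, $\beta_k\le C_\phi\int_{k-2}^{k+2}|g|\to0$. Thus the $\beta_k$ are bounded, and $\sum_{1\le k\le L+1}\beta_k^2=o(\int_0^L|g|)$. Also, $\int_2^Lh=\vartheta\int_0^Lg+O(1)$, where $\vartheta:=\int e^{Hv}\phi(v)\dd v\in[e^{-\epsilon},e^\epsilon]$. Lemma~\ref{lem:response} and \eqref{eq:base} give
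\[
 \Phi_{(-\infty,L]}(g_2+h)+(1-H)L=(\lambda\vartheta+o(1))\int_0^Lg .
\]
So all limit points of $(\Psi(L)+(1-H)L)/\int_0^Lg$ lie in $[\lambda e^{-\epsilon},\lambda e^{\epsilon}]$. Now let $\epsilon\downarrow0$.

\textit{Part 1:} If $\Lambda_f(\infty)$ is finite, Theorem~\ref{thm:main} applies with $F(t):=\max\{|f(1)|,|f(t+1)|\}$. If it is infinite and $f(t)=o(t^H)$, part 2 applies.

In the remaining case, $f(t)\to\pm\infty$, and there are $\epsilon>0$ and times $t_n\ge1$ with $|f(t_n)|\ge\epsilon t_n^H$ and $t_{n+1}\ge2^{1/H}t_n$. We take $t_1$ so large that $f(t_1)$ has the sign of the limit. With this sign, define $\tilde f:=f$ on $(0,t_1)$ and
\[
 \tilde f:=\pm\max\{|f(t_1)|,\ \epsilon t_n^H/n\}\quad\text{on }[t_n,t_{n+1}).
\]
Then $\tilde f$ is a monotone boundary with $\tilde f(t)=o(t^H)$. The interval $[t_n,t_{n+1})$ contributes at least $\epsilon/(2Hn)$ to $\int|\tilde f(t)|t^{-1-H}\dd t$, so $\Lambda_{\tilde f}(\infty)=\pm\infty$. Finally, $\tilde f\le f$ if $f\to\infty$, and $\tilde f\ge f$ if $f\to-\infty$. Part 2, applied to $\tilde f$, completes the proof.
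\end{proof}

\begin{remark}
The proofs do not give closed formulas for $C(f)$ or $\lambda$, and we have not tried to optimize $\kappa$.
\end{remark}

\section{Related quantities}\label{sec:related}
We consider the steady-state current of \cite{ors}, its continuous-time analogue, and the last zero:
\[
 \hat J_N:=\frac12\Big(1+\sum_{n=1}^{N-1}e^{X_n}\Big)^{-1},\qquad J_T:=\Big(\int_0^Te^{X_t}\dd t\Big)^{-1},\qquad z_-:=\sup\{t\in(0,1):X_t=0\}.
\]
Molchan (\cite{molchan}) found the exact asymptotics of $\E{J_T}$. In \cite{ab}, the moments $\E{J_T^k}$ and the probability $\pr{z_-<\epsilon}$ are estimated up to logarithmic factors. Theorem~\ref{thm:main} allows very irregular boundaries, so we can apply it to random ones and remove these factors.

\begin{prop}\label{prop:related}
Let $H\in(0,1)$ and $k>0$. There are constants $C_1,C_2,C_3,\kappa\in(0,\infty)$ such that, as $N,T\to\infty$ and $\epsilon\downarrow0$,
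\begin{gather*}
 \E{\hat J_N^k}\sim C_1N^{-(1-H)},\qquad \E{J_T^k}\sim C_2T^{-(1-H)},\\
 \pr{z_-<\epsilon}=C_3\,\epsilon^{1-H}(1+O(\epsilon^\kappa)).
\end{gather*}
\end{prop}

\begin{proof}
Fix $\gamma$ with $\max\{0,2H-1\}<\gamma<H$. Let $E_1,E_2,\dots$ be independent standard exponential variables. By the Borel--Cantelli lemma, $\log E_n=O(\log n)$ a.s. By a union bound, $\sup_nn^{-\gamma}\max\{\log E_n,0\}$ has moments of all orders. All auxiliary random objects below are independent of each other and of $X$.

\textit{Discrete current:} Let $\xi$ be gamma distributed with shape $k$ and scale $1$, so that $\E{e^{-\xi x}}=(1+x)^{-k}$. Put $f(n):=\log(E_n/\xi)$ for integers $n\ge1$, and $f:=\infty$ elsewhere. Then
\[
 2^k\,\E{\hat J_N^k}=\E{\exp\Big(-\xi\sum_{n=1}^{N-1}e^{X_n}\Big)}=\E{p_f(N-1)} .
\]
Theorem~\ref{thm:main} applies to almost every realization of $f$. The bound \eqref{eq:uniform} holds with a random $A$ that has moments of all orders. Dominated convergence gives the claim with $C_1=2^{-k}\E{C(f)}$.

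\textit{Continuous current:} Let $\Pi$ be a Poisson process on $(0,\infty)\times\R$ with intensity $e^y\dd t\dd y$. Put $f(t):=\inf\{y:(t,y)\in\Pi\}$, with $\inf\emptyset=\infty$. Almost surely, $f$ is bounded below on bounded sets and $f(t)\to\infty$ as $t\downarrow0$. The variables $e^{f_*(n)}$ are independent and standard exponential. For $s>0$, the formula for Poisson void probabilities gives
\[
 Q_T(s):=T^{1-H}\,\E{e^{-s/J_T}}=\E{T^{1-H}p_{f-\log s}(T)} .
\]
As before, $Q_T(s)$ tends to a limit in $(0,\infty)$, and $Q_T(s)\le C(1+|\log s|)^C$ by \eqref{eq:uniform}. Since
\[
 T^{1-H}\,\E{J_T^k}=\frac1{\Gamma(k)}\int_0^\infty s^{k-1}Q_T(s)\dd s,
\]
it remains to show that $Q_T(s)\le Cs^{-k-1}$ for $s\ge2$ and $T\ge1$, where $C$ may depend on $k$.

Let $\bar X:=\int_0^1X_t\dd t$ and $h(t):=\E{X_t\bar X}$. The function $h$ is continuous, and $h(t)=O(1+t^{2H-1})=O(t^\gamma)$ as $t\to\infty$. Jensen's inequality gives $1/J_T\ge e^{\bar X}$, so
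\[
 e^{-s/J_T}\le\exp(-se^{\bar X}/2)\,e^{-1/J_T}\le Cs^{-k-1}e^{-(k+1)\bar X}e^{-1/J_T}.
\]
By the Cameron--Martin formula and \eqref{eq:uniform},
\begin{align*}
 \E{e^{-(k+1)\bar X}e^{-1/J_T}}&=C\,\E{\exp\Big(-\int_0^Te^{X_t-(k+1)h(t)}\dd t\Big)}\\
 &=C\,\E{p_{f+(k+1)h}(T)}\le CT^{-(1-H)},
\end{align*}
as required.

\textit{Last zero:} By Lemma~\ref{lem:lip}, the maximum of $Z$ on a compact interval has a continuous distribution function. Hence symmetry and self-similarity give
\[
 \pr{z_-<\epsilon}=2\,\pr{X_t<0,\ \epsilon\le t<1}=2\,p_f(1/\epsilon),
\]
where $f=\infty$ on $(0,1)$ and $f=0$ on $[1,\infty)$. The claim follows from part 1 of Theorem~\ref{thm:main}.
\end{proof}

\begin{thebibliography}{AGP18}
\bibitem[Aur11]{aurzada} F.~Aurzada, \emph{On the one-sided exit problem for fractional Brownian motion}, Electron. Commun. Probab. \textbf{16} (2011), 392--404.
\bibitem[AB13]{ab} F.~Aurzada and C.~Baumgarten, \emph{Persistence of fractional Brownian motion with moving boundaries and applications}, J. Phys. A \textbf{46} (2013), 125007; arXiv:1301.0424.
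\bibitem[AGP18]{agp} F.~Aurzada, N.~Guillotin-Plantard and F.~P\`ene, \emph{Persistence probabilities for stationary increment processes}, Stochastic Process. Appl. \textbf{128} (2018), 1750--1771.
\bibitem[Bog98]{bogachev} V.~I.~Bogachev, \emph{Gaussian measures}, American Mathematical Society, 1998.
\bibitem[CT73]{ct} J.-M.~Combes and L.~Thomas, \emph{Asymptotic behaviour of eigenfunctions for multiparticle Schr\"odinger operators}, Comm. Math. Phys. \textbf{34} (1973), 251--270.
\bibitem[FS97]{fs} T.~Funaki and H.~Spohn, \emph{Motion by mean curvature from the Ginzburg--Landau $\nabla\phi$ interface model}, Comm. Math. Phys. \textbf{185} (1997), 1--36.
\bibitem[HS94]{hs} B.~Helffer and J.~Sj\"ostrand, \emph{On the correlation for Kac-like models in the convex case}, J. Stat. Phys. \textbf{74} (1994), 349--409.
\bibitem[Lif95]{lifshits} M.~A.~Lifshits, \emph{Gaussian random functions}, Kluwer, 1995.
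\bibitem[Men14]{menz} G.~Menz, \emph{A Brascamp--Lieb type covariance estimate}, arXiv:1402.5160, 2014.
\bibitem[Mol99]{molchan} G.~M.~Molchan, \emph{Maximum of a fractional Brownian motion: probabilities of small values}, Comm. Math. Phys. \textbf{205} (1999), 97--111.
\bibitem[M\"on26]{moench} C.~M\"onch, \emph{Local structure at the maximum and sharp persistence asymptotics of rough fractional Brownian motion}, arXiv:2607.21374, 2026.
\bibitem[Nov81]{novikov} A.~A.~Novikov, \emph{On estimates and the asymptotic behavior of nonexit probabilities of a Wiener process to a moving boundary}, Math. USSR-Sb. \textbf{38} (1981), 495--505.
\bibitem[ORS13]{ors} G.~Oshanin, A.~Rosso and G.~Schehr, \emph{Anomalous fluctuations of currents in Sinai-type random chains with strongly correlated disorder}, Phys. Rev. Lett. \textbf{110} (2013), 100602.
\bibitem[PR22]{pengrao} Q.~Peng and N.~Rao, \emph{Fractional Brownian motion: local modulus of continuity with refined almost sure upper bound and first exit time from one-sided barrier}, arXiv:2207.10247, 2022.
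\bibitem[Uch80]{uchiyama} K.~Uchiyama, \emph{Brownian first exit from and sojourn over one sided moving boundary and application}, Z. Wahrsch. Verw. Gebiete \textbf{54} (1980), 75--116.
\end{thebibliography}
\end{document}
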